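\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{definition}{Definition}

\newcommand{\TT}{\mathcal{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ta}{\tilde{\alpha}}

\begin{document}

\title{On the complexity of unknotting number one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We show that deciding whether a knot diagram represents a knot of unknotting number one lies in NP.
  There is no hypothesis on the knot, and no appeal to any conjecture.
  The main topological step is a singly exponential bound on the length of an unknotting arc in a minimal genus Seifert surface.
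  The main algorithmic step extends Haraway and Hoffman's construction of small triangulations for exteriors of normal surfaces.
  We obtain a small triangulation of the uncut manifold in which the surface is a subcomplex.
\end{abstract}

\section{Introduction}

\subsection{Our main results}

A nontrivial knot has \emph{unknotting number one} when some diagram of it becomes a diagram of the unknot after one crossing change.
The decision problem {\sc unknotting number one} takes a knot diagram with $n$ crossings and asks whether the knot has this property.
The crossing to be changed need not appear in the given diagram, and the definition puts no limit on where one must look for it.
We prove that a positive answer nevertheless has a short proof.

\begin{theorem}\label{thm:main}
  {\sc Unknotting number one} lies in NP.
  In particular, it can be decided in polynomial space and in time $2^{n^{O(1)}}$.
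\end{theorem}

Our starting point is the method by which Haraway and Hoffman \cite{HH} certify that a normal surface is essential.
Such a surface may have exponentially many normal discs.
But almost all of its exterior is an $I$-bundle, so the exterior has a small triangulation, to which one can apply other certificates and the theory of taut sutured manifolds.
We apply this idea to a Seifert surface.
A crossing change involves both sides of the surface, so we must also remember how the exterior is glued back together.
The following theorem does this, and may be useful elsewhere.

\begin{theorem}\label{thm:pair}
  Let $\TT$ triangulate a compact orientable 3-manifold with $t$ tetrahedra.
  Let $S$ be a connected orientable normal surface of weight $w$ whose boundary has weight $b>0$.
  There is a certificate from which one can construct, and verify, a triangulation of the pair $(\TT,S)$ that subdivides the given triangulation of $\partial\TT$.
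  The time required is polynomial in $t$, $b$, $|\chi(S)|$ and $\log w$.
\end{theorem}

We organize the certificate around a theorem of Scharlemann and Thompson.
It says that an unknotting crossing change takes place along an arc $\alpha$ crossing a Hopf band in a minimal genus Seifert surface $F$.
This does not bound $\alpha$, since one surface can contain infinitely many Hopf bands \cite[Cor.~3.2]{CL}.
The infinitude comes from an $I$-bundle in the exterior of $F$.
We show that if $\alpha$ travels too far through this $I$-bundle, then a certain subsurface of $F$ is incompressible.
That subsurface spans a Hopf link, which gives a contradiction.

The outcome, Proposition~\ref{prp:length}, is that $\alpha$ can be written down with polynomially many bits.
We then describe the changed knot by a small triangulation with Dehn fillings written in binary, and exhibit its spanning disc as a normal surface.

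\subsection{Brief review of related work}

Lackenby's survey \cite{LacSurvey} asks whether {\sc unknotting number one} is decidable at all, and we know of no upper bound in the literature on its complexity for general knots.
There are solutions for special classes, notably McCoy's for alternating knots \cite{McCoy} and Gordon and Luecke's for large algebraic knots \cite{GL}.
There are also strong obstructions, such as that of Ozsv\'ath and Szab\'o \cite{OS}.
Borodzik and Politarczyk \cite{BP} recently gave an algorithm for \emph{algebraic} unknotting number one.
In the other direction, computing the unlinking number of a link is NP-hard \cite{dMRST,KT}.

The works closest to ours are two.
Lackenby \cite{LacExc} finds all genus-reducing twists of order at least two on a non-satellite knot.
His argument needs a surgery of distance greater than one in order to move the surgery curve off product discs and annuli, so it excludes ordinary crossing changes.
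Coward and Lackenby \cite{CL} find all unknotting crossing changes of genus one knots.
The plan of studying Hopf bands through their product discs is theirs.

Proposition~\ref{prp:passed} below is proved with Gabai's hierarchies \cite{Gabai} and Scharlemann's index \cite{Sch}, as in \cite{LacExc}.
Its hypothesis is a version of the right-veering condition of Honda, Kazez and Mati\'c \cite{HKM}.
Cutting fibre surfaces along arcs is studied in \cite{BIRS}.
The descending chain in Lemma~\ref{lem:corner} is of the kind used in \cite{CoL,BCSZ}.

On the algorithmic side, the exterior construction of \cite{HH} rests on work of Lackenby \cite{LacKnotted} and of Agol, Hass and Thurston \cite{AHT}.
Recent certificates built on the same tools include those of Baroni \cite{Baroni} and Lackenby \cite{LacHier}.
Lemma~\ref{lem:tree} is a discrete form of Gaboriau's theorem on independent generators for systems of isometries \cite{Gaboriau}.
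Proposition~\ref{prp:disc} adapts an argument of Jaco and Oertel \cite{JO} to Dehn fillings, in the spirit of Jaco and Sedgwick \cite{JS}.

\section{Background}

We use triangulations and normal surfaces as in \cite{HH,Matveev}.
All 3-manifolds are orientable.
We call a quantity \emph{polynomial} when it is bounded by a universal polynomial in the size of the input, and \emph{exponential} when its logarithm is polynomial.
Normal coordinates are written in binary.

A normal surface cuts the tetrahedra into cells.
A cell between adjacent parallel normal discs is a \emph{prism}.
The other 3-cells are \emph{exceptional}, and there are $O(t)$ of them.
The part of a face between adjacent parallel normal arcs is a \emph{rectangle}.

\begin{lemma}[{\cite[Lemma 6.1 and its proof]{HLP}}]\label{lem:hlp}
  The fundamental nonnegative integer solutions of a homogeneous integer linear system are exponential in the number of bits needed to write the system.
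\end{lemma}

\begin{proposition}[\cite{AHT}]\label{prp:aht}
  Given $k$ isometries between subintervals of $\{1,\dots,N\}$, one can count the orbits of the equivalence relation they generate in time polynomial in $k$ and $\log N$.
  One can find the components of a normal surface, and their homeomorphism types, in time polynomial in $t$ and the logarithm of its weight.
\end{proposition}

Adding one more isometry and counting again decides whether two given points lie in the same orbit.

\begin{proposition}[{\cite[Prop.~13]{HH}, \cite[Thm.~9.3]{LacKnotted}}]\label{prp:exterior}
  Let $S$ be a normal surface of weight $w$ whose components are tori or discs, no two normally isotopic.
  Its exterior has a triangulation of size polynomial in $t$, computable in time polynomial in $t$ and $\log w$.
\end{proposition}

One triangulates the exceptional cells one at a time, and triangulates the union of the prisms as an $I$-bundle.
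The statement in \cite{HH} is for connected surfaces.
The proof is the same here, since Lackenby's theorem allows disconnected surfaces, and each base surface has genus at most two.
A boundary triangle lying in $\partial\TT$ lies in an exceptional cell or in a strip of rectangles.

\begin{theorem}[{\cite{JO}, \cite[4.1.36, 4.1.37, 6.3.21]{Matveev}}]\label{thm:summands}
  Let $Q$ be triangulated and irreducible.
  Let $\gamma\subset\partial Q$ be a simplicial multicurve, possibly empty, with $\partial Q-\gamma$ incompressible.
  Let $S$ be a connected two-sided normal surface that is incompressible and has no $\partial$-compression disjoint from $\gamma$.
  Suppose $S$ has least weight under isotopies preserving $\gamma$, and is a sum of two or more connected normal surfaces.
  Then no summand is a sphere or a disc disjoint from $\gamma$.
  If $\gamma$ is empty, no summand is a compressible or $\partial$-parallel torus.
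\end{theorem}

\begin{theorem}[Mijatovi\'c \cite{Mij}]\label{thm:jsj}
  In any triangulation of a nontrivial knot exterior, the union of the JSJ tori is isotopic to a normal surface of exponential weight.
\end{theorem}

We will sometimes change the triangulation of a boundary surface.
Suppose the edges of a coarser triangulation are edge paths in the given one.
Attach a collar carrying the fine triangulation on the inside and the coarse one on the outside, and cone its walls and 3-cells.
We call this \emph{adding a collar}.
For example, after a polynomial subdivision we can give a boundary torus two triangles, with any two simplicial curves that cross once among the edges.

We need two results about an orientable surface $F$ of genus $g\geq1$ with one boundary component.
A \emph{twist} of an ideal triangulation of $F$ is a power of a Dehn twist about a normal curve meeting each edge a universally bounded number of times.

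\begin{theorem}[Lackenby and Yazdi \cite{LY}]\label{thm:flips}
  Any two ideal triangulations $\tau,\tau'$ of $F$ are related by a sequence of flips and twists.
  The length of the sequence and the number of bits in each exponent are polynomial in $g$ and $\log(2+i(\tau,\tau'))$.
\end{theorem}

A \emph{unicorn} of two arcs in minimal position is an embedded arc made of an initial segment of each.

\begin{theorem}[\cite{HPW,GT}]\label{thm:arcgraph}
  Let $g\geq2$.
  The arc graph of $F$ is $7$-hyperbolic, and every unicorn of two arcs lies within distance $6$ of every geodesic between them.
  A pseudo-Anosov map has stable translation length at least $c/g^2$, for a universal $c>0$.
\end{theorem}

Gadre and Tsai state the last bound for the curve graph.
It passes to the arc graph because the natural coarse map from arcs to curves is uniformly Lipschitz.
We also have $d(x,y)\leq 1+\log_2(1+i(x,y))$ in the arc graph.
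Indeed, follow $x$ until it first meets $y$, then follow the half of $y$ that meets $x$ less often.
The new arc misses $y$ and meets $x$ at most $(i(x,y)-1)/2$ times.

Our conventions for sutured manifolds are those of \cite[\S3]{LacExc}.
The boundary of $Q$ is divided into $R_-$ and $R_+$ by curves $\gamma$, the \emph{sutures}.
It is \emph{taut} when $Q$ is irreducible and $R_\pm$ are incompressible and norm-minimizing.
A \emph{product disc} is a properly embedded disc crossing $\gamma$ twice.
Its arcs in $R_-$ and $R_+$ are its \emph{bottom} and \emph{top}.
It is \emph{essential} when its boundary is essential in $\partial Q$.
Decomposing along a product disc preserves tautness.

\begin{theorem}[{\cite{Gabai,Sch}; see \cite[\S3]{LacExc}}]\label{thm:hierarchy}
  Let $Q_0$ be a connected taut sutured manifold with nonempty sutures, and let $C$ be a knot in $Q_0$ that lies in no ball.
  There are sutured decompositions $Q_0\to Q_1\to\dots\to Q_k$ along surfaces disjoint from $C$ such that:
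  \begin{enumerate}
  \item[(a)] no boundary curve of a decomposing surface $\Sigma$ that misses the sutures bounds a disc in $R_\pm$ or in $\Sigma$;
  \item[(b)] $Q_k$ consists of taut balls and one component $V\supset C$, whose boundary is a torus with a nonempty family of essential sutures.
  \end{enumerate}
  In any sequence of decompositions satisfying (a), if the last manifold is taut then all are.
\end{theorem}

The exterior of a Seifert surface $F$ in $S^3$ is a sutured manifold $M$ whose boundary is the double of $F$.
It is taut when $F$ is a minimal genus Seifert surface for a knot.
For an arc $\alpha$ properly embedded in $F$, let $C(\alpha)$ be the double of $\alpha$ pushed into the interior of $M$.
This is a crossing circle, and $\pm1$ surgery on it changes a crossing.

\begin{theorem}[Scharlemann and Thompson]\label{thm:st}
  Suppose a crossing change unknots a nontrivial knot $K$.
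  \begin{enumerate}
  \item[(a)] $K$ has a minimal genus Seifert surface that is a plumbing of a Hopf band with another surface, and the crossing circle is isotopic to $C(\alpha)$ for a cocore $\alpha$ of the band.
    The crossing change untwists the band.
    (See \cite[Prop.~3.1]{ST89}, \cite{Kob} and \cite[Thm.~2.1]{CL}.)
  \item[(b)] The arc of the crossing change can be isotoped off any companion torus.
    (See \cite{ST88,ST89} and \cite[\S1]{GL}.)
  \end{enumerate}
\end{theorem}

\section{Certificates}

\subsection{Spanning trees in normal surfaces}

The normal arcs of a normal surface $S$ are the edges of a graph $S^{(1)}$.
Call the arcs of one type in one face a \emph{family}.
Each family is linearly ordered.
The next lemma finds a spanning tree that hardly changes when each normal arc is pushed to its neighbor.
It is the key to Theorem~\ref{thm:pair}, whose proof we complete in the appendix.

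\begin{lemma}\label{lem:tree}
  If $S$ is connected and two-sided, then $S^{(1)}$ has a spanning tree that meets each family in an interval, possibly empty.
\end{lemma}

\begin{proof}
  Let $G$ be minimal among connected spanning subgraphs meeting each family in an interval.
  Then each arc at an end of one of these intervals disconnects $G$.

  Suppose $G$ has an embedded cycle $e_1,\dots,e_k$.
  Coorient $S$.
  Let $e_i(s)$ be the arc $s$ places from $e_i$ in its family, in the direction of the coorientation at $e_i$.
  As long as they all exist, the $e_i(s)$ form a closed walk, since consecutive arcs move their common endpoint the same way along an edge of $\TT$.
  Take the largest $s$ for which all the $e_i(s)$ lie in $G$.
  For some $i$ there is no arc $e_i(s+1)$ in $G$, so $e_i(s)$ disconnects $G$.
  The walk must therefore use it again, say $e_j(s)=e_i(s)$ with $j\neq i$.
  Since $e_j\neq e_i$, we have $s>0$, and the two arcs arrived from opposite directions.
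  Then $e_i(s+1)=e_j(s-1)$ lies in $G$, a contradiction.
\end{proof}

\subsection{Discs in Dehn fillings}

A slope with polynomially many bits can require exponentially many tetrahedra to fill.
So we certify discs without triangulating the filling.
Recall that on a torus with two triangles, each slope has a unique normal representative, and this crosses each edge in only one direction.

\begin{proposition}\label{prp:disc}
  Let $U$ be a triangulation whose boundary includes two-triangle tori $P_0,\dots,P_m$, with slopes $r_0,\dots,r_m$ given in binary.
  Let $\hat U$ be the filling along $r_1,\dots,r_m$.
  Suppose $\hat U$ embeds in $S^3$ and $r_0$ bounds a disc in $\hat U$.
  Then there is a certificate, verifiable in polynomial time, that $r_0$ bounds a disc in $\hat U$.
\end{proposition}

\begin{proof}
  Consider connected planar surfaces $S\subset U$ whose boundary is one normal copy of $r_0$ together with normal copies of the other $r_i$.
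  We call the latter curves punctures.
  Capping them gives a disc $\hat S\subset\hat U$.
  Let $\kappa(S)$ be the pair (number of punctures, weight), ordered lexicographically, and choose $S$ with least $\kappa$.

  We may take $S$ to be normal.
  If normalization calls for a compression, we perform it and keep the component containing $r_0$.
  It cannot call for an isotopy across an interior edge, since that lowers the weight.
  Suppose it calls for a $\partial$-compression along a segment of a boundary edge.
  The segment spans an annulus of $P_i-\partial S$.
  Since $S$ is two-sided, the annulus joins two different curves of $\partial S$.
  Adding the annulus to $S$ and compressing removes two punctures, which is impossible.

  Consider the cone of normal vectors that use only quadrilateral types of $S$ and have boundary $\sum k_ir_i$, with the $k_i\geq0$ as extra integer variables.
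  We claim $S$ is fundamental in this cone.
  If not, write $S=S_1+S_2$ with disjoint boundaries, with $r_0\subset\partial S_1$, and with as few double curves as possible.
  As usual, both summands are then connected.
  We have $\chi(\hat S_1)+\chi(\hat S_2)=1$.
  If $\chi(\hat S_2)\leq0$, then $\hat S_1$ is a disc with smaller $\kappa$.
  So $\hat S_2$ is a sphere.

  The double curves cut $\hat S_1$ and $\hat S_2$ into \emph{patches}, and some patch is a disc.
  Choose a disc patch $D_0$ with least $\kappa$, and let $c$ be its boundary.
  The curve $c$ has two copies in $\hat S$.
  One bounds $D_0$, and the other bounds a subdisc $D_0'$ of $\hat S$.
  We have $\kappa(D_0)=\kappa(D_0')$, since otherwise we could replace the larger by a copy of the smaller.

  Suppose $D_0'$ begins with the patch across $c$ from $D_0$ in the same summand.
  Make the irregular exchange along $c$.
  If the two discs are disjoint, this swaps them.
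  If they are nested, it splits off a closed surface of weight zero.
  Either way we get a disc with the same $\kappa$.
  An irregular exchange creates an arc in a face with both ends on one edge, and we ruled this out above.

  So $D_0'$ begins in the other summand.
  It is not a single patch, since then exchanging along $c$ alone would remove a double curve.
  Thus it properly contains a disc patch $D_1$.
  By minimality $\kappa(D_1)=\kappa(D_0)$, so the annulus $D_0'-D_1$ has $\kappa=(0,0)$.
  Repeat with $D_1$.
  The sequence of patches is eventually periodic.
  The annuli of one period join into a closed immersed surface that passes each double curve either straight or by the regular exchange.
  This is an immersed normal surface of weight zero, which is absurd.
  The claim follows.

  By Lemma~\ref{lem:hlp}, $S$ has exponential weight.
  Its vector is the certificate.
  The verifier checks the boundary, and uses Proposition~\ref{prp:aht} to check that $S$ is connected and $\chi(\hat S)=1$.
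\end{proof}

\subsection{Hopf bands}

From here until \S\ref{sec:final}, $K$ is a knot of unknotting number one, other than a trefoil or the figure-eight knot.
It has a diagram with $n$ crossings and genus $g\leq n$.
Let $E$ be its exterior and let $P_0=\partial E$.
Let $E_0$ be the JSJ piece containing $P_0$.
The other boundary tori $T_i$ of $E_0$, if any, bound nontrivial knot exteriors $J_i$.

Suppose an arc $\alpha$ and a simple closed curve $h$ in a Seifert surface cross once.
The \emph{lasso} $\beta$ is the embedded arc that follows $\alpha$ from one end to $h$, goes once around $h$, and returns the same way.

\begin{lemma}\label{lem:hopf}
  $E_0$ is hyperbolic, and linking number with $K$ vanishes on each $T_i$.
  There is a cooriented minimal genus Seifert surface $F\subset E_0$, with $\alpha$, $h$ and $\beta$ as above, such that:
  \begin{enumerate}
  \item[(a)] some product disc in $E_0$ has bottom $\alpha$ and top $\alpha^+$, the image of $\alpha$ under a left or right Dehn twist about $h$;
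  \item[(b)] $F$ cut along $\beta$ spans a Hopf link;
  \item[(c)] after a $\pm1$ surgery on $C(\alpha)$ in $E_0$, the longitude on $P_0$ bounds a disc.
  \end{enumerate}
\end{lemma}

\begin{proof}
  By Theorem~\ref{thm:st}(b), the knotted solid torus bounded by $T_i$ contains an unknot with the same winding number as $K$.
  That number must be zero.
  Hence $E_0$ is not a cable space or a composing space.
  Trefoils are the only torus knots of unknotting number one \cite{KM}, so $E_0$ is hyperbolic.

  Take $F$ and $\alpha$ from Theorem~\ref{thm:st}(a), and let $h$ be the core of the Hopf band.
  For one coorientation, the band provides a product disc $D$ from $\alpha$ to $\alpha^+$ \cite[\S2]{CL}.
  Let $F_2$ be $F$ with the whole band removed, including the plumbing square.
  After the band is untwisted, compressing along $h$ yields $F_2$.
  So $\partial F_2$ is the unknot.
  Cutting $F$ along $\beta$ detaches the band from one side of the square, leaving the boundary connected sum of $F_2$ with a Hopf band.
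  This gives (b).

  To move into $E_0$, isotope $F$ to meet the $T_i$ minimally.
  The tori then cut $F$ into essential pieces.
  So an arc of $F$ that is properly homotopic off $T_i$ in $E$ is isotopic off $T_i$ in $F$.
  By Theorem~\ref{thm:st}(b) this applies to $\alpha$, and to $\alpha^+$, which is homotopic to $\alpha$ across $D$.
  We may thus assume that $\alpha$, $\alpha^+$, $h$ and $\beta$ miss the tori.
  By an innermost disc argument, we may assume $D$ misses them too.

  The curves $F\cap T_i$ are null-homologous in $T_i$.
  Replace $F\cap J_i$ by annuli in a thin collar of $T_i$, and discard closed components.
  This does not raise the genus.
  It changes neither $D$, nor $C(\alpha)$, nor the link in (b).

  Finally, let $E_0'$ be $E_0$ after the surgery, and let $Q$ be its prime summand containing $P_0$.
  If $Q$ contained some $T_i$, it would have incompressible boundary.
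  Then $\pi_1(J_i)$ would inject into the group of the unknot.
  So $\partial Q=P_0$, and $\pi_1(Q)$ injects into the group of the unknot.
  Thus $Q$ is a solid torus, which gives (c).
\end{proof}

We now triangulate.
From the diagram, build a polynomial triangulation of $E$ with a simplicial meridian and longitude crossing once \cite[\S7]{HLP}.
Theorem~\ref{thm:jsj} and Proposition~\ref{prp:exterior} give a polynomial triangulation of $E_0$.
Add a collar so that $P_0$ has two triangles, with the meridian and longitude as edges.

\begin{lemma}\label{lem:weight}
  In this triangulation, $F$ is isotopic to a normal surface of exponential weight whose boundary has weight two.
\end{lemma}

\begin{proof}
  Give $F$ least weight.
  Its boundary is the normal longitude, of weight two.
  Write $F$ as a sum of fundamental surfaces.
  Exactly one summand has boundary, and it has $\chi\leq1$.
  The others are closed and orientable.
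  By Theorem~\ref{thm:summands} and atoroidality they have $\chi\leq-2$, so there are at most $g$ of them.
  Apply Lemma~\ref{lem:hlp}.
\end{proof}

Theorem~\ref{thm:pair} now gives a polynomial triangulation of $(E_0,F)$.
Fix an ideal triangulation $\tau$ of $F$ whose arcs are simplicial in a polynomial subdivision.
Let $M$ be the sutured exterior of $F$ in $S^3$, and let $M_0=M\cap E_0$.
Our goal is to bound $i(\alpha,\tau)$.

\subsection{Product discs}

\begin{lemma}\label{lem:window}
  There are at most $6g$ disjoint essential product discs in $M_0$ such that decomposing along them leaves no essential product disc.
  Their bottoms $X$ and tops $Y$ can be chosen with $i(X,\tau)$ and $i(Y,\tau)$ exponential.
\end{lemma}

\begin{proof}
  First let $Q$ be a connected, irreducible, triangulated sutured manifold with $\partial Q-\gamma$ incompressible.
  We claim that if $Q$ has an essential product disc, then it has one whose boundary has exponential length.

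  No component of $R_\pm$ is a disc, since $Q$ is not a ball.
  So we may add a collar so that, on boundary components with sutures, there is one vertex on each suture and no other vertex.
  Write a least weight essential product disc $D$ as a sum of fundamental surfaces.
  One summand $D'$ crosses $\gamma$ twice.
  The others miss $\gamma$, so they have $\chi\leq0$ by Theorem~\ref{thm:summands}.
  Hence $D'$ is a product disc.
  If $\partial D'$ bounded a disc in $\partial Q$, that disc would contain at most one vertex, and $\partial D'$ would be a vertex link.
  This link would be a component of $\partial D$, which is impossible.
  The claim follows from Lemma~\ref{lem:hlp}.

  Now suppose we have $j$ disjoint nonparallel essential product discs in $M_0$, of total boundary weight $w_j$.
  Normalize them, which does not raise $w_j$.
  By Proposition~\ref{prp:exterior}, the decomposed manifold has a triangulation with simplicial sutures whose size is polynomial, independently of $w_j$.
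  If it has an essential product disc, the claim gives one whose boundary has exponentially many normal arcs.
  Push this boundary off the copies of the old discs.
  Each normal arc contributes $O(w_j+1)$ to its length in $\partial M_0$, since it lies in an exceptional cell, in a strip of rectangles, or in a copy of an old disc.
  So $w_{j+1}+1\leq 2^{p(n)}(w_j+1)$ for a fixed polynomial $p$.
  The double of $F$ holds at most $6g-3$ disjoint nonparallel essential curves, so the process stops in time.
\end{proof}

Take a regular neighborhood of the suture and these discs, and add the complementary balls.
This is a product in $M_0$.
Its bottom and top are connected essential subsurfaces $W_-,W_+\subset F$ containing $\partial F$.
It defines a homeomorphism $\phi\colon W_-\to W_+$ fixing $\partial F$, with $\phi(X)=Y$.

Any other product disc can be isotoped to meet ours in arcs from $R_-$ to $R_+$, and these cut it into inessential product discs.
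So its bottom is isotopic into $W_-$.
Since $R_+$ is incompressible, its top is the image of its bottom under $\phi$.
In particular, $\alpha\subset W_-$ and $\phi(\alpha)=\alpha^+$.

Give the interior of $F$ a complete hyperbolic metric of finite area, and make all our arcs geodesic.
Identify the universal cover with the upper half-plane, with a cusp at $\infty$.
The parabolic points correspond to the boundary lines of the universal cover of $F$.
Each end of an essential arc gives a vertical lift $(\infty,z)$.
We call $z$ a \emph{coordinate} of that end.
It is defined up to the covering translations fixing $\infty$.

Let $\widetilde W_-$ be the component of the preimage of $W_-$ at $\infty$.
Let $A\leq\pi_1(F)$ be its stabilizer, and let $\Lambda=A\cdot\infty-\{\infty\}$.
Lift $\phi$ so that it fixes the boundary line at $\infty$ pointwise.
This gives an injection $\phi_*\colon A\to\pi_1(F)$ and an equivariant increasing map $\phi\colon\Lambda\to\RR$.

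\begin{definition}
  A real number $z$ is \emph{passed} when $x<z<\phi(x)$ for some $x\in\Lambda$.
\end{definition}

\subsection{Cutting a Seifert surface along an arc}

This subsection proves the following criterion for incompressibility.

\begin{proposition}\label{prp:passed}
  Let $\beta$ be an essential arc in $F$.
  If the coordinates of both its ends are passed, then the sutured exterior of $F$ cut along $\beta$ is taut.
\end{proposition}

The \emph{index} of a compact surface $S$ is $I(S)=-2\chi(S)+|S\cap\gamma|$.
A connected orientable surface has negative index only if it is a sphere or a disc missing $\gamma$.
We need a version of Scharlemann's monotonicity of index that is valid in covering spaces.

\begin{lemma}\label{lem:index}
  Let $Q\to Q'$ be a decomposition along $\Sigma$ satisfying Theorem~\ref{thm:hierarchy}(a), with $R_\pm(Q')$ incompressible.
  We allow $Q$ to be noncompact.
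  Let $C$ be a knot disjoint from $\Sigma$.
  Let $S$ be a compact oriented surface properly embedded in the exterior of $C$, with no component of negative index, meeting $\partial N(C)$ in one curve that is homotopically nontrivial in $Q$.
  Then $Q'$ contains such a surface $S'$, with the same curve on $\partial N(C)$ and with $I(S')\leq I(S)$.
\end{lemma}

\begin{proof}
  We may compress $S$, or $\partial$-compress it along an arc of $R_\pm(Q)$, and then discard components of negative index.
  This never raises the index and never discards the curve on $\partial N(C)$.
  Using these moves and isotopy, minimize first $|\partial S\cap\partial\Sigma|$ and then the number of circles in $S\cap\Sigma$, without raising the index.
  Let $S'$ be $S$ cut along $\Sigma$.
  Each arc of $S\cap\Sigma$ adds one to $\chi$ and creates two crossings with the new sutures.
  So $I(S')=I(S)$.

  Suppose $S'$ has a component of negative index.
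  It is a disc meeting $\Sigma$, whose boundary bounds a disc $D$ in $R_\pm(Q')$.
  Copies of $\partial\Sigma$ divide $D$ into pieces of $\Sigma$ and of $R_\pm(Q)$.
  By condition (a), none of the dividing curves is closed.
  If there are none, then $D\subset\Sigma$, and we can compress $S$ along an innermost circle in $D$.
  Otherwise there is an outermost bigon.
  If it lies in $R_\pm(Q)$, we isotope $\partial S$ across it.
  If it lies in $\Sigma$, it contains a compression or a $\partial$-compression of the permitted kind.
  Every case contradicts minimality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:passed}]
  Let $p,q$ be the endpoints of $\beta$, and let $b\subset\partial M$ be its double.
  Orient $\beta$ from $p$ to $q$.
  Its left and right sides double to the two sides of $b$.

  Suppose $x<z<\phi(x)$, where $z$ is the coordinate at $p$.
  Then there are paths from $p$ in $R_-$ and $R_+$ that are homotopic in $M$ rel endpoints, and whose lifts end on the boundary lines $x$ and $\phi(x)$.
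  The same holds at $q$.
  For this proof only, make all these paths and $\beta$ geodesic in a metric on $F$ with geodesic boundary.
  Each lifted path then meets the lift of $\beta$ only at its initial point.
  Reversing an arc exchanges its sides.
  So, after possibly renaming the sides:
  \begin{equation}\label{eq:sides}
    \begin{array}{l}
      \text{at $p$, the path in $R_-$ is on the left and the path in $R_+$ is on the right;}\\
      \text{at $q$, the path in $R_-$ is on the right and the path in $R_+$ is on the left.}
    \end{array}
  \end{equation}

  \emph{Two discs in a cover.}
  Lift $b$ to a bi-infinite path in the universal cover $\widetilde M$.
  The lifts of $p$ and $q$ divide it into segments $b_j$, each in one component of the preimage of $R_\pm$.
  At the initial point of $b_j$, the two paths above lift to a simple closed curve $c_j\subset\partial\widetilde M$.
  It bounds a disc, so it separates its component of $\partial\widetilde M$.

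  We claim $c_j$ and $c_{j+1}$ are disjoint.
  By \eqref{eq:sides}, their arcs in the component containing $b_j$ lie on opposite sides of $b_j$.
  Their other arcs are geodesics with distinct endpoints, so they cross at most once.
  A single crossing is impossible because $c_j$ separates.

  Let $O_j$ be the side of $c_j$ containing the interior of $b_j$.
  Then $c_{j+1}\subset O_j$, and $c_j$ misses the closure of $O_{j+1}$.
  Hence that closure lies in $O_j$.
  So all the $c_j$ are disjoint, and each meets the lift of $b$ just once.

  In particular $b$ has infinite order.
  Let $\widehat M$ be the cover with group $\langle b\rangle$, and let $\hat b$ be the closed lift of $b$.
  The $c_j$ project to two disjoint null-homotopic simple curves.
  These bound disjoint product discs $G_p,G_q$ in $\widehat M$.
  Each crosses $\hat b$ exactly once, at the lift of $p$ or of $q$.

  It follows that $b$ is not homotopic into a $\pi_1$-injective torus in $M$.
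  Such a torus would lift to a properly embedded open annulus, along which we could push $\hat b$ off the compact disc $G_p$.

  \emph{A hierarchy.}
  Let $C=C(\beta)$.
  Let $H$ be the annulus in a collar of $\partial M$ that joins $b$ to $\partial N(C)$.
  It is part of the crossing disc, so its slope on $\partial N(C)$ is the preferred longitude $\lambda$.
  Apply Theorem~\ref{thm:hierarchy} to $Q_0=M$ and $C$.

  We claim $V$ is a solid torus with core $C$.
  Push $\partial V$ slightly inward.
  The exterior of $C$ in $M$ is irreducible, and $\partial V$ separates its two boundary components, so $\partial V$ is incompressible there.
  After removing trivial curves of $H\cap\partial V$, a subannulus of $H$ joins $\lambda$ to an essential curve $c\subset\partial V$.
  By the previous paragraph, $\partial V$ compresses in $M$.
  Since $V$ lies in no ball, it is a solid torus.
  Write $c$ as $w$ preferred longitudes plus $v$ meridians of $V$.
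  The subannulus gives $c$ the framing $wv$, so $wv=0$.
  Since $b$ is nontrivial, $w\neq0$.
  Thus $v=0$ and $w=\pm1$, which proves the claim.

  Suppose the sutures of $V$ do not have slope $\lambda$.
  Then surgery on $C$ with slope $\lambda$ makes $Q_k$ taut, and hence makes $M$ taut.
  In the surgered manifold, $H$ extends to a product disc.
  Decomposing along it gives $M$ with a 2-handle attached along $b$.
  This is the sutured exterior of $F$ cut along $\beta$, which is therefore taut.

  \emph{The remaining slope.}
  Suppose instead that the sutures have slope $\lambda$.
  Then $Q_k$ itself is taut, so every $R_\pm(Q_i)$ is incompressible.
  Lift the hierarchy to $\widehat M$.
  Incompressibility and condition (a) persist.
  Let $\hat C$, $\hat H$ and $\hat V$ be the homeomorphic lifts that go with $\hat b$.
  We remove a neighborhood of $\hat C$ only, and ignore the other lifts of $C$.

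  Make $G_p$ and $G_q$ vertical in the collar near $\hat b$.
  Each then becomes an annulus with one meridional boundary curve, meeting $\hat H$ in one spanning arc.
  Orient both so that their boundaries cross $\hat b$ from left to right.
  By \eqref{eq:sides}, $\partial G_p$ passes from $R_-$ to $R_+$ at $p$, and $\partial G_q$ passes from $R_+$ to $R_-$ at $q$.
  So we can orient $\hat H$ so that $\hat b$ crosses the sutures in the opposite direction at both points.

  Let $S$ be the oriented double curve sum of the three annuli.
  It is an annulus.
  The three had six suture crossings, and the sum removes two at $p$ and two at $q$.
  So $I(S)=2$.
  On $\partial N(\hat C)$, its boundary is one curve, the sum of two meridians and $\pm\lambda$.

  Apply Lemma~\ref{lem:index} along the lifted hierarchy.
  In the end, the component containing this curve lies in $\hat V-N(\hat C)\cong T^2\times I$ and has index at most $2$.
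  Its boundary on $\partial\hat V$ has algebraic intersection $\pm2$ with each suture, and there are at least two sutures.
  It also has $\chi\leq0$.
  So its index is at least $4$, a contradiction.
\end{proof}

\subsection{The length of an unknotting arc}

We return to the arcs of Lemma~\ref{lem:hopf}.

\begin{proposition}\label{prp:length}
  The arc $\alpha$ in Lemma~\ref{lem:hopf} can be chosen with $i(\alpha,\tau)$ exponential.
\end{proposition}

If $g=1$, then $K$ is not fibred, and $M$ has only one essential product disc up to isotopy \cite[Prop.~5.1]{CL}.
So $\alpha\in X$, and Lemma~\ref{lem:window} suffices.
For the rest of this subsection we assume $g\geq2$.

The arcs $X$ cut $W_-$ into discs and collars of closed curves.
So each component of $\alpha-X$ cuts off a disc from $F$ cut along $X$.
A geodesic entering this disc must leave through $X$ or end at the cusp.
The same holds for $\alpha^+$ and $Y$.
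By Lemma~\ref{lem:window}, there is therefore an exponential number $L$ such that:
\begin{itemize}
\item each lift of an arc of $X$ meets at most $L$ lifts of arcs of $Y$, and conversely;
\item each closed segment of $\alpha$ whose interior does not cross $X$ crosses $Y$, and crosses $\tau$, at most $L$ times;
\item each closed segment of $\alpha^+$ whose interior does not cross $Y$ crosses $X$ at most $L$ times.
\end{itemize}
We also take $L$ to exceed a large constant multiple of $g$.

If $F$ is a fibre, then $E_0=E$ and $\phi$ is the pseudo-Anosov monodromy.
In this case each $\phi^j(\alpha)$ also satisfies Lemma~\ref{lem:hopf}, by flowing around the fibration.

\begin{lemma}\label{lem:iterate}
  If $F$ is a fibre, then some $\phi^j(\alpha)$ has polynomial distance from $X$ in the arc graph.
\end{lemma}

\begin{proof}
  Fix $\xi\in X$, and replace $\alpha$ by the iterate minimizing $\Delta=d(\alpha,\xi)$.
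  The map $\phi$ moves both $\alpha$ and $\xi$ a distance at most $D=O(\log L)$.
  By Theorem~\ref{thm:arcgraph}, for some $j=O(g^2(\Delta+1))$ the distance $d(\alpha,\phi^j\alpha)$ exceeds $2\Delta$ by a large constant.
  By hyperbolicity, the geodesics $[\alpha,\phi^j\alpha]$ and $[\xi,\phi^j\xi]$ then come within distance $O(1)$.
  In a hyperbolic graph, a geodesic lies within $O(\log N)$ of any path of length $N$ with the same ends.
  Apply this to paths through the two orbits.
  We get $\Delta\leq2D+O(\log(jD))$, so $\Delta$ is polynomial.
\end{proof}

In the fibred case we replace $\alpha$ by this iterate.

Choose an end of $\alpha$, with lift $\ta=(\infty,a)$.
Put $a^+=\phi(a)$ and $\ta^+=(\infty,a^+)$.
Exactly one lift of $h$ crosses $\ta$.
By Lemma~\ref{lem:hopf}(a), $a^+=\eta(a)$ for a generator $\eta$ of its stabilizer.
Reflecting the half-plane if necessary, assume $a<a^+$.
The two ends of the lasso have coordinates $s=\eta^{-1}(\infty)$ and $s'=\eta(\infty)$, and
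\[ s<a<a^+<s'. \]
The ideal triangles $\Theta=(\infty,a,a^+)$ and $\Theta'=(a,\infty,s)$ project to the two triangles into which $\alpha$ and $\alpha^+$ cut a neighborhood of $h$.
In particular, their interiors embed in $F$.
The corner of $\Theta'$ at $a$ plays the same role for the other end of $\alpha$ as the corner of $\Theta$ at $\infty$ plays for this one.

\begin{lemma}\label{lem:corner}
  The numbers $r$ and $r^+$ of lifts of $X$ and of $Y$ that cross both $\ta$ and $\ta^+$ are exponential.
\end{lemma}

\begin{proof}
  The choice of $L$ gives the following.
  \begin{itemize}
  \item[($*$)] If $\ell$ lifts of $Y$ cross $\ta$, then at least $\ell/L-3L$ lifts of $X$ separate the first of them from the last.
  \end{itemize}
  These lifts of $X$ cross every geodesic that crosses the first and the last.
  So $r\geq r^+/L-3L$.
  The situation is symmetric under exchanging $(\alpha,X,\phi)$ with $(\alpha^+,Y,\phi^{-1})$.
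  We may therefore assume $r\leq r^+$, and it suffices to bound $r$.

  Let $\xi_1,\xi_2,\dots$ be the lifts of $X$ crossing $\ta$, in order from $\infty$.
  They lie in $\widetilde W_-$, and the $\phi\xi_i$ are the lifts of $Y$ crossing $\ta^+$.
  For $i\leq r$, both $\xi_i$ and $\phi\xi_i$ cross both $\ta$ and $\ta^+$.
  Put $\PP_k=\{\xi_1,\dots,\xi_k\}$.
  Let $\rho_k$ be the initial segment of $\alpha$ ending at its $k$th crossing with $X$.

  Define a \emph{strip of length $\ell$} to be a triple $(f,k,\ZZ)$ with $1\neq f\in\pi_1(F)$, $k\leq r$, and $\ZZ$ a set of $\ell\geq1$ lifts in $\PP_k\cap f\PP_k$.
  We require that on each $\zeta\in\ZZ$, the open segment between $\ta$ and $f\ta$ misses the preimage of $\rho_k$.
  Note that $f\in A$, since it carries one lift in $\widetilde W_-$ to another.
  Also $f(\infty)\neq\infty$, since otherwise $\zeta$ would cross $f\zeta$.

  \emph{There is a long strip.}
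  The arcs of $\rho_r-X$ fall into $O(g)$ parallel classes in $F$ cut along $X$.
  So $F$ cut along $X\cup\rho_r$ has at least $r-O(g)$ rectangular regions with two sides on $\rho_r$, whose other two sides are components of $X-\rho_r$.
  There are only $r+O(g)$ such components.
  Gluing along them therefore forms $O(g)$ chains of rectangles.
  No chain closes up, since $\rho_r$ is an arc.
  If $r\geq L^2$, the longest chain lifts to a strip of length at least $r/L$.

  \emph{Strips persist under $\phi$.}
  Let $(f,k,\ZZ)$ be a strip of length $\ell\geq6L^2$.
  We construct a strip $(f',k',\ZZ')$ of length at least $\ell/(2L)$, with $f'=\phi_*(f)$.

  The lifts $\phi\ZZ$ lie in $\phi\PP_k\cap f'\phi\PP_k$.
  So they cross all four of $\ta$, $\ta^+$, $f'\ta$ and $f'\ta^+$.
  Let $\ZZ'$ be the set of lifts of $X$ separating the first of them from the last.
  By ($*$), $|\ZZ'|\geq\ell/(2L)$.
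  Let $k'$ be the number of lifts of $X$ separating $\infty$ from $\phi\xi_k$.
  These lifts cross both $\ta$ and $\ta^+$, so they form $\PP_{k'}$, and $k'\leq r$.
  Each member of $\ZZ'$ separates $\infty$ from a member of $\phi\PP_k$, and separates $f'(\infty)$ from a member of $f'\phi\PP_k$.
  Thus $\ZZ'\subset\PP_{k'}\cap f'\PP_{k'}$.

  Suppose the last requirement fails.
  Then some $\zeta'\in\ZZ'$ lies in $\nu\PP_{k'}$, where $\nu\ta$ crosses $\zeta'$ between $\ta$ and $f'\ta$.
  Since $\alpha$ is simple, $\nu\ta$ also crosses the first and last members of $\phi\ZZ$ between $\ta$ and $f'\ta$.
  One of these, say $\phi\zeta$, separates $\nu(\infty)$ from $\zeta'$, and hence from $\nu\phi\xi_k$.
  So $\phi\zeta\in\nu\phi\PP_k$, and in particular $\nu=\phi_*(\nu_0)$ for some $\nu_0\in A$.

  Now $\phi\zeta$ cuts off corresponding corners of the triangles $\Theta$, $\nu\Theta$ and $f'\Theta$, whose interiors are disjoint.
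  Hence $\nu\ta^+$ crosses it between $\ta^+$ and $f'\ta^+$.
  Apply $\phi^{-1}$.
  We find that $\zeta\in\nu_0\PP_k$, and that $\nu_0\ta$ crosses $\zeta$ between $\ta$ and $f\ta$.
  This contradicts the definition of the original strip.

  Consequently, if $r\geq(2L)^{m+4}$, there are strips with elements
  \[ f_0,\quad f_1=\phi_*(f_0),\quad\dots,\quad f_m=\phi_*^m(f_0). \]
  It remains to show that $m$ must be polynomial.

  \emph{Suppose $F$ is not a fibre.}
  Put $A_0=A$ and $A_{j+1}=\phi_*^{-1}(A_j\cap\phi_*A)$.
  This is a descending chain, and $f_0\in A_m$.
  Each $A_j$ is the group of a connected essential subsurface $W_j$ containing $\partial F$.
  Indeed, when two such subsurfaces have their boundaries in minimal position, the component of their intersection containing $\partial F$ carries the intersection of their groups.
  Since $f_0(\infty)\neq\infty$, no $W_j$ with $j\leq m$ is an annulus.

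  The number $3\,\mathrm{genus}(W_j)+|\partial W_j|$ drops at each proper inclusion.
  So if $m\geq3g$, then $A_{j+1}=A_j$ for some $j<m$.
  Then $\phi(W_j)$ is isotopic into $W_j$.
  Being homeomorphic to $W_j$, it is isotopic onto it.
  The product over $W_j$ thus closes up to a surface bundle in $E_0$ containing $P_0$.
  Since $F$ is not a fibre, this bundle has another boundary torus.
  That torus is incompressible, and linking number with $K$ is nonzero on it, so it is parallel to no $T_i$.
  It is not parallel to $P_0$ either, since $A_j$ is nonabelian.
  This contradicts the hyperbolicity of $E_0$.
  So $m<3g$.

  \emph{Suppose $F$ is a fibre.}
  Let $u_j$ be the projection of the geodesic $(\infty,f_j(\infty))$.
  Then $u_j=\phi^j(u_0)$.
  The $j$th strip gives some $\rho_k$ and a segment $\delta$ of an arc $\xi\in X$ that meets $\rho_k$ only at its ends.
  The arc $u_j$ runs out along $\rho_k$, across $\delta$, and back along $\rho_k$.
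  So it is simple.

  Let $v$ be the unicorn that follows $\xi$ from one end until it first meets $\rho_k$, and returns along $\rho_k$.
  Both $u_j$ and $v$ lie in the embedded graph $\rho_k\cup\delta\cup v$, which has boundedly many edges, and they use each edge at most twice.
  So $d(u_j,v)=O(1)$.
  By Theorem~\ref{thm:arcgraph}, $d(u_j,X)\leq d(\alpha,X)+O(1)$, and
  \[ cm/g^2\leq d(u_0,u_m)\leq2\,d(\alpha,X)+O(1). \]
  This is polynomial by Lemma~\ref{lem:iterate}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:length}]
  Let $\xi=(x,y)$ be a lift of $X$ crossing $\ta$.
  Then $x,y\in\Lambda$, with $x<a<y$ and $\phi(x)<a^+<\phi(y)$.
  Consider the inequalities
  \[ y\leq a^+,\qquad a\leq\phi(x),\qquad x<s,\qquad s'<\phi(y). \]
  The first fails only if $\xi$ crosses $\ta^+$.
  The second fails only if $\phi\xi$ crosses $\ta$.
  The third fails only if $\xi$ cuts off the corner of $\Theta'$ at $a$, or enters $\Theta'$ and ends at $s$.
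  The fourth fails only if $\phi\xi$ cuts off the corner of $\eta\Theta'=(a^+,s',\infty)$ at $a^+$, or enters that triangle and ends at $s'$.

  At most $12g$ lifts of $X$, or of $Y$, end in a given corner of an embedded triangle.
  So by Lemma~\ref{lem:corner}, applied at both ends of $\alpha$, only exponentially many lifts $\xi$ violate one of the four inequalities.

  If some lift satisfied all four, we would have
  \[ x<s<\phi(x)\qquad\text{and}\qquad y<s'<\phi(y). \]
  Both coordinates of the lasso would be passed.
  By Proposition~\ref{prp:passed}, $F$ cut along $\beta$ would be incompressible.
  But this surface is connected with $\chi=2-2g<0$, and it spans a Hopf link, whose group is abelian.
  This is a contradiction.

  Hence $i(\alpha,X)$ is exponential, and so is $i(\alpha,\tau)\leq L\,(i(\alpha,X)+1)$.
\end{proof}

\subsection{Unknotting number one}\label{sec:final}

We can now assemble the certificate.

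\begin{proof}[Proof of Theorem \ref{thm:main}]
  Recognition of any fixed knot type lies in NP \cite[Thm.~1.2]{LacReid}.
  This deals with the trefoils and the figure-eight knot.
  For other knots, the verifier triangulates the exterior as above and reads a certificate with five parts.

  \begin{enumerate}
  \item A certificate that the knot is nontrivial \cite[Thm.~1.1]{LacKnotted}.

  \item A normal surface, possibly empty.
    The verifier checks that it consists of tori, no two normally isotopic.
    It cuts along them by Proposition~\ref{prp:exterior}, keeps the component $E_1$ containing $P_0$, and adds the collar at $P_0$.

  \item A normal surface $F$ in $E_1$, with a certificate as in Theorem~\ref{thm:pair}.
    The verifier checks that $F$ is connected and orientable, that its boundary is the normal longitude, and that $\chi(F)\geq1-2n$.
    It triangulates $(E_1,F)$ and chooses $\tau$.

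  \item A sequence of flips and twists starting at $\tau$, an edge $\alpha$ of the final ideal triangulation, and a sign.

    The verifier makes a triangulated copy of $F\times I$ for each move.
    For a flip, its two ends carry the old and new ideal triangulations.
    For the $k$th power of a twist about $c$, it drills $c\times\{1/2\}$ from a product, and records in binary the filling slope $\pm1/k$ that realizes the twist.
    It stacks these copies to form a block $\Pi$.
    It then cuts $E_1$ along $F$, and inserts $\Pi$ followed by its mirror image.
    After the fillings, the result is again $E_1$, and $\alpha$ is simplicial in the middle copy of $F$.

    The meridian is still simplicial, since we may extend it by an arc across the boundary annulus of $\Pi$ and the mirror image of that arc.
    So $C(\alpha)$ and its punctured crossing disc are simplicial in a polynomial subdivision.
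    The verifier drills $C(\alpha)$, records the slope $\pm1$ with the given sign, and adds collars to $P_0$ and to the drilled tori.

  \item A certificate as in Proposition~\ref{prp:disc} that the longitude bounds a disc after all the fillings.
  \end{enumerate}

  Each step takes time polynomial in $n$ and the length of the certificate.
  If all checks succeed, then the knot is nontrivial, $C(\alpha)$ is a crossing circle for it, and the changed knot bounds a disc.
  So the knot has unknotting number one.
  Note that the verifier need not know that the tori are essential or that $F$ has minimal genus.

  Conversely, suppose the knot has unknotting number one.
  For part 2 we use the tori $T_i$, which have exponential weight by Theorem~\ref{thm:jsj}.
  For part 3 we use the surface of Lemmas~\ref{lem:hopf} and~\ref{lem:weight}.
  For part 4 we use the arc of Proposition~\ref{prp:length}.
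  It extends to an ideal triangulation $\tau'$ with $i(\tau,\tau')$ exponential.
  To see this, take one arc from each of the $O(g)$ parallel classes of $\tau-\alpha$, slide their ends along $\alpha$ to $\partial F$, discard trivial and repeated arcs, and add diagonals to the complementary polygons.
  Theorem~\ref{thm:flips} then gives a sequence of polynomial size.
  Finally, the filled manifold lies in the exterior of the changed knot, so it embeds in $S^3$.
  Part 5 therefore exists by Lemma~\ref{lem:hopf}(c) and Proposition~\ref{prp:disc}.
\end{proof}

\section{Discussion}

We have made no attempt to optimize the polynomials, and the certificate is not practical as it stands.
The Dehn fillings are needed only because we have not ruled out an unknotting arc that spirals exponentially many times around a curve of $F$.

\begin{question}
  Can the exponents of the twists in the certificate be bounded by a polynomial in $n$?
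\end{question}

Our method does not certify a negative answer.
A knot may have very many minimal genus Seifert surfaces, and one would have to exclude them all at once.

\begin{question}
  Does {\sc unknotting number one} lie in coNP?
\end{question}

Nor does the method extend directly to unknotting number two.
The first of two crossing changes need not lower the genus, so Theorem~\ref{thm:st} gives no Hopf band to start from.

\section*{Appendix}

\begin{proof}[Proof of Theorem \ref{thm:pair}]
  In this proof, \emph{few} means $O(t+b+|\chi(S)|)$.

  \emph{A graph in $S$.}
  Start with the tree of Lemma~\ref{lem:tree}.
  Add every normal arc that lies on an exceptional cell or on $\partial\TT$.
  Add at most $2-\chi(S)$ further arcs so that the complement in $S$ consists of open discs.
  Call the result $\Gamma$.
  Let $\Gamma'$ be $\Gamma$ together with each arc adjacent, in its family, to an arc of $\Gamma$.
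  Because the tree meets each family in an interval, $\Gamma'$ is that tree plus few arcs.
  So $\Gamma'$ is connected, it has few independent cycles, and its complement consists of open discs.

  \emph{A graph in the base of the prisms.}
  Glue the prisms along their common rectangles.
  This gives an $I$-bundle over a surface $B$, with one polygon for each prism.
  Every component of $B$ has boundary, and $\partial B$ has few edges.
  The horizontal boundary $B'$ of the bundle double covers $B$, with an involution $\sigma$, and it is made of pieces of the two sides of $S$.
  Let $\Omega\subset B$ consist of the edges whose rectangle has a side in $\Gamma$.
  It contains $\partial B$ and every vertex of $B$.

  We claim that the components of $B-\Omega$ are open discs.
  Each component of $B'-\Gamma$ is a copy of a component of $S-\Gamma$, and so is an open disc.
  The preimage of $B-\Omega$ is $(B'-\Gamma)\cap\sigma(B'-\Gamma)$.
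  A simple closed curve in this intersection bounds a disc in each of the two sets.
  These discs coincide, since $B'$ has no sphere component.
  So the components of the preimage are open discs.
  The claim follows, since an open disc has no free involution.

  Thus each component of $\Omega$ meets $\partial B$.
  The preimage of $\Omega$ in $B'$ maps to two copies of $\Gamma'$, injectively on edges.
  So $\Omega$ too has few independent cycles.

  \emph{Pruning.}
  Mark the vertices of $\partial B$.
  Repeatedly delete unmarked leaves of $\Omega$, and then mark the remaining branch vertices.
  What is left consists of few \emph{long edges}, which are paths between marked vertices.
  Next mark the vertices of $S$ that lie on exceptional cells, on $\partial S$, or at an end of the fibre over a marked vertex of $B$.
  Prune $\Gamma'$ in the same way, again leaving few long edges.
  In both graphs, the complementary regions remain open discs.

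  A long edge of $\Omega$ has two lifts to $B'$.
  Each gives a path in $\Gamma'$ between marked vertices that repeats no edge.
  So each is a concatenation of few long edges of $\Gamma'$.

  We now have a cell structure on $\TT$ in which $S$ is a subcomplex.
  Its 3-cells are the exceptional cells and the products over the regions of $B$.
  Its 2-cells are the regions of $S$, the products over the long edges of $\Omega$, and the remaining faces of exceptional cells.
  There are few cells, and each has a boundary of polynomial size.
  Coning the 2-cells and then the 3-cells gives the desired triangulation.
  No two cells in $\partial\TT$ were merged, so it subdivides the original boundary triangulation.

  \emph{Verification.}
  The certificate lists the intervals making up $\Gamma$ and the two sets of marked vertices.
  The graphs $\Gamma$, $\Gamma'$ and $\Omega$ are given by polynomially many isometries between intervals of integers.
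  So is the adjacency relation of normal discs across arcs outside $\Gamma$.
  This remains true after splitting polynomially many vertices into their half-edges.
  Proposition~\ref{prp:aht} therefore lets the verifier make the following checks.

  It checks that $\Gamma$ is connected and spanning, and contains the required arcs.
  It checks that $S-\Gamma$ has $\chi(S)-\chi(\Gamma)$ components, which holds exactly when they are all discs.
  It checks that the required vertices are marked.
  It splits $\Omega$ and $\Gamma'$ at their marked vertices, and checks by counting components that the results are forests.
  It checks that each tree contains one or two of the split half-edges.
  The trees containing two are the long edges.

  The cyclic order of half-edges at a marked vertex is read from $\TT$, and this determines the boundaries of the regions.
  Finally, the verifier must find which marked vertices and half-edges of $S$ lie over each long edge of $\Omega$, and in what order.
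  It does so by splitting $\Omega$ at the corresponding vertices and testing connectivity.
  These data determine all the attaching maps, in polynomial time.
\end{proof}

\end{document}
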